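# A superlogarithmic lower bound for secret sharing on graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct explicit graphs on $n$ vertices for which sharing a single bit requires shares of average length $2^{\Omega(\sqrt{\log n\log\log n})}$. The bound holds for arbitrary, possibly nonlinear, schemes, even with error $1/10$ in both correctness and privacy. The previous lower bound was $\Omega(\log n)$. For conditional disclosure of secrets, our result implies a superpolynomial communication lower bound for fully robust two-server protocols.

## 1 Introduction

We prove a lower bound on the share size of secret sharing schemes on graphs. In such a scheme every vertex of a graph receives a share of a secret bit. The two ends of any edge can recover the bit, whereas an independent set learns nothing about it. The question is whether every graph on $n$ vertices has a scheme with shares of length
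$$O(\log n),\quad\text{or at least}\quad(\log n)^{O(1)}. \tag{1}$$
We show that the answer is negative. For every $n$ there is an explicit bipartite graph on $n$ vertices for which the average share must have length at least
$$\exp\Big(\big(\tfrac1{\sqrt2}-o(1)\big)\sqrt{\ln n\,\ln\ln n}\Big). \tag{2}$$
For the graphs we construct, we determine the optimal share size up to a constant factor.

Secret sharing was introduced by Shamir [17] and Blakley [5], and the case of graphs has been studied since the work of Brickell and Davenport [9]. By a theorem of Erdős and Pyber [13], shares of length $O(n/\log n)$ suffice for every graph. A lower bound of $\Omega(\log n)$ was proved by van Dijk [12] in 1995; see also [7, 11]. For one-bit secrets the same bound holds already for the complete graph, by an argument of Kilian and Nisan (see [8]). To our knowledge, nothing better was known for any graph, even for perfect schemes. Beimel and Farràs [3] discuss this gap and show that almost all graphs admit shares of length $n^{o(1)}$.

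Our proof is based on the simulation of the chase by Hannula and Kontinen [15], who used it to axiomatize conditional independence and inclusion dependencies. They store further rows of a relation in new variables. Their Start Axiom makes a conditionally independent copy, their Chase Rule joins parts of two rows, and their Inclusion Introduction rule names the remaining entries of the joined row. In their notation, a perfect scheme with secret $s$ and shares $x_a$ satisfies the atoms
$$=\!(x_a,x_b,s)\quad\text{for edges }ab,\qquad x_I\perp s\quad\text{for independent sets }I. \tag{3}$$

We take the same three steps with random variables. First we copy a sharing $X$ of $0$ over a random independent set $I$, obtaining a sharing $Y$ of $1$. Then, for an edge $ab$, we join $X_a$ with $Y_b$. This pair need not occur in any sharing, but it does occur in the table of the reconstruction function, and we introduce a new variable for the output. The output is $0$ if $b\in I$, and it is $1$ if $a\in I$. The new ingredient is a graph with a random independent set that samples every neighbourhood well. If the shares are short, this forces the output to be $0$ on most edges and also $1$ on most edges.

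Stronger bounds are known in neighbouring settings. For linear schemes, some graphs require shares of length $\Omega(\sqrt n)$ [4]. For arbitrary schemes, polynomial bounds are known once the minimal authorized sets may have three elements [2]. For general access structures, Csirmaz [10] proved the bound $\Omega(n/\log n)$, and Williamson [18] has recently removed the logarithmic loss. These results do not apply to arbitrary schemes on graphs.

Two of our tools are standard. Copying over a set of random variables is the method of Zhang and Yeung [19]. The principle that a short description which fits a random sample must fit most of the population is Occam's razor [6], and we use an entropy form of it similar to that of [16]. We also note that the Kilian–Nisan argument already compares sharings of different secrets.

## 2 Preliminaries

In this section we define secret sharing on graphs and collect the facts needed later. All random variables take finitely many values, and $\log$ and the entropy $H$ are in base $2$. We write $[k]=\{1,\dots,k\}$, and $x_J$ for the restriction of a tuple $x$ to the index set $J$. The set of neighbours of a vertex $a$ is $N(a)$.

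### 2.1 Secret sharing on graphs

**Definition 4.** Let $G=(V,E)$ be a graph and let $\varepsilon\ge0$. An *$\varepsilon$-scheme* for $G$ consists of finite sets $D_a$ for $a\in V$, two distributions $P_0,P_1$ on $\prod_{a\in V}D_a$, and a function $F_{ab}:D_a\times D_b\to\{0,1\}$ for each edge $ab$, such that the following hold.

- *Correctness.* If $s\in\{0,1\}$ and $X\sim P_s$, then $\Pr[F_{ab}(X_a,X_b)\ne s]\le\varepsilon$ for every edge $ab$.
- *Privacy.* For every independent set $I$, the marginals of $P_0$ and $P_1$ on $I$ have total variation distance at most $\varepsilon$.

The *total share size* is $\sum_{a\in V}\log|D_a|$. A $0$-scheme is called *perfect*.

It is no restriction that $F_{ab}$ is defined on all of $D_a\times D_b$, since it can be given any value on pairs that never occur. A scheme for longer secrets yields a scheme for one bit by fixing two secrets, so our lower bounds apply to it as well.

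The next lemma is our counterpart of the Start Axiom of [15].

**Lemma 5.** *Fix an $\varepsilon$-scheme. Let $R$ be a random variable, and let $I$ be an independent set determined by $R$. There are random variables $X,Y$, jointly distributed with $R$, such that conditionally on any value of $R$,*
$$X\sim P_0,\qquad Y\sim P_1,\qquad \Pr[X_I\ne Y_I]\le\varepsilon .$$

*Proof.* Given $R$, draw $(X_I,Y_I)$ from a maximal coupling of the two marginals on $I$. Extend $X_I$ according to the conditional distribution under $P_0$, and extend $Y_I$ according to the conditional distribution under $P_1$. ∎

Thus each of $X$ and $Y$ is independent of $R$, although the pair $(X,Y)$ need not be.

### 2.2 Entropy and codes

We use Occam's razor in the following form.

**Lemma 6.** *Let $W$ be a random variable. For each value $w$ of $W$, let $g_w$ be a real random variable on the same probability space with $\mathbb E\,2^{g_w}\le1$. Then $\mathbb E\,g_W\le H(W)$.*

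*Proof.* Let $\pi(w)=\Pr[W=w]$. We have $\pi(W)2^{g_W}\le\sum_w\pi(w)2^{g_w}$ pointwise, and the right-hand side has expectation at most $1$. By Jensen's inequality,
$$\mathbb E\,g_W-H(W)=\mathbb E\log\big(\pi(W)2^{g_W}\big)\le0. \qquad ∎$$

No independence between $W$ and the variables $g_w$ is assumed here.

For a prime $p>k$ and $1\le d\le k$, let
$$\mathrm{RS}_p(k,d)=\{(f(1),\dots,f(k)) : f\in\mathbb F_p[t],\ \deg f<d\}$$
be the Reed–Solomon code. Polynomial interpolation gives the only property of it that we need.

**Proposition 7.** *For every $J\subseteq[k]$ with $|J|=d$, the map $c\mapsto c_J$ is a bijection from $\mathrm{RS}_p(k,d)$ onto $\mathbb F_p^J$.*

## 3 The graphs

In this section we define one graph for each integer $r\ge3$.

**Definition 8.** Let
$$k=\lceil r^2/\ln r\rceil,\qquad K=\binom kr .$$
Let $p$ and $q$ be the least primes with $p\ge20k$ and $q\ge20kK$, and put
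$$\mathcal A=\mathrm{RS}_q(k,r+1),\qquad \mathcal C=\mathrm{RS}_p(k,r).$$
The bipartite graph $G_r$ is defined as follows.

- Its sides $A$ and $B$ are disjoint copies of $\mathcal A\times\mathbb F_p^k$. For a vertex $(\alpha,u)$, we call $\alpha$ its *address* and $u$ its *value*.
- A *pattern* is a set $J\subseteq[k]$ of size $r$. Vertices $(\alpha,u)$ and $(\beta,v)$ *agree on $J$* if $\alpha_J=\beta_J$ and $u_J=v_J$.
- A vertex of $A$ and a vertex of $B$ are adjacent if they agree on some pattern.

There are $K$ patterns, and $G_r$ has $n_r=2q^{r+1}p^k$ vertices. By Proposition 7, a vertex agrees on a given pattern with exactly $qp^{k-r}$ vertices of the opposite side.

For each vertex $a$ we define a distribution $\mu_a$ on $N(a)$. Choose a pattern uniformly, and then choose uniformly a vertex of the opposite side that agrees with $a$ on it. For $a\in A$ and $b\in B$ this gives
$$\mu_a(b)=\frac{|\{J: a\text{ and }b\text{ agree on }J\}|}{Kqp^{k-r}}=\mu_b(a). \tag{9}$$

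**Lemma 10.** *As $r\to\infty$, we have $\ln K=(1+o(1))\,r\ln r$ and $\ln n_r=(1+o(1))\,r^2\ln r$.*

*Proof.* The first claim follows from $(k/r)^r\le K\le(ek/r)^r$ and $\ln(k/r)=(1+o(1))\ln r$. By Bertrand's postulate, $p\le40k$ and $q\le40kK$. Hence $k\ln p=O(r^2)$ and $\ln q=\ln K+O(\ln r)$. It follows that $\ln n_r=(r+1)\ln K+O(r^2)$, which gives the second claim. ∎

## 4 Upper bound

We first record what the usual construction from a cover by complete bipartite graphs gives for $G_r$.

**Theorem 11.** *The graph $G_r$ has a perfect scheme in which every share has $K$ bits.*

*Proof.* For every pattern $J$ and every $\gamma\in\mathbb F_q^J\times\mathbb F_p^J$, choose an independent uniform bit $t_{J,\gamma}$. For each $J$, the vertex $(\alpha,u)$ receives one bit. With $\gamma=(\alpha_J,u_J)$, this bit is $t_{J,\gamma}$ if the vertex is in $A$, and $t_{J,\gamma}\oplus s$ if it is in $B$.

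Adjacent vertices recover $s$ from any pattern on which they agree. For each $(J,\gamma)$, an independent set holds at most one of $t_{J,\gamma}$ and $t_{J,\gamma}\oplus s$. Its shares therefore have the same distribution for both values of $s$. ∎

## 5 Lower bound

In this section we show that Theorem 11 is optimal up to a constant factor. In subsection 5.1 we construct a random independent set of $G_r$ and prove a sampling property for it. This part makes no reference to secret sharing. The property is applied to schemes in subsection 5.2.

### 5.1 Random independent sets

Informally, we assign each word of $\mathcal C$ to one side of the graph, and take the vertices of that side which have the word as their value. The values are first shifted by random amounts that depend on the address. The shifts make it hard to describe which neighbours of a vertex are taken.

**Definition 12.** Let $R=(z,\chi)$, where
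$$z:[k]\times\mathbb F_q\to\mathbb F_p\qquad\text{and}\qquad\chi:\mathcal C\to\{A,B\}$$
are independent uniformly random functions. For $\alpha\in\mathcal A$, write
$$z(\alpha)=(z(1,\alpha_1),\dots,z(k,\alpha_k)).$$
Let $I$ be the set of vertices $(\alpha,u)$ such that $u+z(\alpha)\in\mathcal C$ and the vertex lies on the side $\chi(u+z(\alpha))$.

**Lemma 13.** *The set $I$ is always independent, and each vertex belongs to $I$ with probability $\rho=\frac12p^{r-k}$.*

*Proof.* Suppose that $(\alpha,u)$ and $(\beta,v)$ belong to $I$ and agree on a pattern $J$. Then $u+z(\alpha)$ and $v+z(\beta)$ are words of $\mathcal C$ with the same restriction to $J$. They are equal by Proposition 7, so the two vertices lie on the same side.

For the second claim, note that $u+z(\alpha)$ is uniform on $\mathbb F_p^k$ and independent of $\chi$, and that $|\mathcal C|=p^r$. ∎

The sampling property says that a large set of neighbours cannot nearly avoid $I$ unless its description has entropy of order $K$.

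**Theorem 14.** *Let $a$ be a vertex of $G_r$. Let $W$ and $Y$ be random variables jointly distributed with $R$, where $Y$ is independent of $R$. Let $T=T(W,Y)\subseteq N(a)$ be a set determined by $W$ and $Y$. Then*
$$\mathbb E\,\mu_a(T)\le\frac1{10}+\frac3{2\rho}\,\mathbb E\,\mu_a(T\cap I)+\frac3K\,H(W).$$

*Proof.* By symmetry we may assume that $a=(\alpha,u)\in A$. If $T(w,y)$ is undefined for some pair of values $w,y$, we let it be empty.

For each pattern $J$, choose $\beta^J$ uniformly among the addresses that coincide with $\alpha$ on $J$. These choices are made independently of each other and of $(R,W,Y)$. By Proposition 7, $\beta^J_i$ is uniform on $\mathbb F_q$ for each $i\notin J$. Let
$$N_J=\{(\beta^J,v)\in B : v_J=u_J\}.$$
This set has $p^{k-r}$ elements. By the definition of $\mu_a$, every set $U\subseteq B$ determined by $(R,W,Y)$ satisfies
$$\mathbb E\sum_J|U\cap N_J|=Kp^{k-r}\,\mathbb E\,\mu_a(U). \tag{15}$$

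We first describe $N_J\cap I$. Put $\bar u=u+z(\alpha)$, and let $c^J$ be the unique word of $\mathcal C$ that coincides with $\bar u$ on $J$. Consider the vertex
$$b^J=(\beta^J,\ c^J-z(\beta^J))\in B .$$
Since $z(\beta^J)$ and $z(\alpha)$ coincide on $J$, we have $b^J\in N_J$. For any $(\beta^J,v)\in N_J$, the word $v+z(\beta^J)$ coincides with $\bar u$ on $J$. Hence this word lies in $\mathcal C$ exactly when it equals $c^J$. Therefore
$$N_J\cap I=\begin{cases}\{b^J\}&\text{if }\chi(c^J)=B,\\ \emptyset&\text{otherwise.}\end{cases} \tag{16}$$

Next we show that most of these intersections behave as independent samples. Call a pattern $J$ *good* if the following hold for every $i\notin J$:

1. $c^J_i\ne\bar u_i$;
2. $\beta^J_i\ne\alpha_i$, and $\beta^J_i\ne\beta^{J'}_i$ for every pattern $J'\ne J$.

The word $\bar u$ is uniform on $\mathbb F_p^k$, and $c^J$ depends only on $\bar u_J$. So for a given $i\notin J$, condition 1 fails with probability $1/p$. Condition 2 asks the uniform element $\beta^J_i$ to avoid at most $K$ elements that are independent of it, so it fails with probability at most $K/q$. Thus
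$$\Pr[J\text{ is not good}]\le\frac kp+\frac{kK}q\le\frac1{10}. \tag{17}$$

Now condition on
$$Q=\big(Y,\ (\beta^J)_J,\ z(\alpha)\big).$$
This fixes the sets $N_J$, the words $c^J$, and the set of good patterns. The pair $(Y,(\beta^J)_J)$ is independent of $R$. Hence, given $Q$, the values of $\chi$ and the values of $z$ at all arguments other than $(1,\alpha_1),\dots,(k,\alpha_k)$ are still independent and uniform.

If $J$ is good, then by condition 1 the words $c^J$ and $\bar u$ coincide exactly on $J$. So distinct good patterns have distinct words $c^J$. By condition 2, the arguments $(i,\beta^J_i)$ with $J$ good and $i\notin J$ are pairwise distinct, and none of them has the form $(i,\alpha_i)$. We conclude that, given $Q$,
$$\text{the pairs }(b^J,\chi(c^J)),\ J\text{ good, are independent and uniform on }N_J\times\{A,B\}. \tag{18}$$

It remains to apply Lemma 6. For a fixed value $w$ of $W$, define
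$$\tau_J(w)=\frac{|T(w,Y)\cap N_J|}{p^{k-r}},\qquad h_J(w)=|T(w,Y)\cap I\cap N_J|,$$
and let
$$g_w=\sum_{J\text{ good}}\Big(\frac{\tau_J(w)}3-h_J(w)\Big).$$
The set $T(w,Y)$ and the numbers $\tau_J(w)\in[0,1]$ are determined by $Q$. By (16) and (18), given $Q$, the variables $h_J(w)$ with $J$ good are independent bits with means $\tau_J(w)/2$. Therefore
$$\mathbb E\big[2^{g_w}\mid Q\big]=\prod_{J\text{ good}}2^{\tau_J(w)/3}\Big(1-\frac{\tau_J(w)}4\Big)\le1,$$
where we used $1-t\le e^{-t}$ and $(\ln2)/3<1/4$. Hence $\mathbb E\,2^{g_w}\le1$, and Lemma 6 gives $\mathbb E\,g_W\le H(W)$.

On the other hand, (15) with $U=T$, together with (17), gives
$$\mathbb E\sum_{J\text{ good}}\tau_J(W)\ge K\,\mathbb E\,\mu_a(T)-\frac K{10}.$$
Similarly, (15) with $U=T\cap I$ gives
$$\mathbb E\sum_{J\text{ good}}h_J(W)\le\frac K{2\rho}\,\mathbb E\,\mu_a(T\cap I).$$
Consequently,
$$H(W)\ge\frac K3\Big(\mathbb E\,\mu_a(T)-\frac1{10}\Big)-\frac K{2\rho}\,\mathbb E\,\mu_a(T\cap I),$$
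and the claim follows by rearranging. ∎

### 5.2 Lower bound proof

We now apply the sampling property at both ends of every edge.

**Theorem 19.** *Every $\varepsilon$-scheme for $G_r$ has total share size at least $\big(\frac2{15}-\varepsilon\big)\,n_rK$.*

*Proof.* Let $R$ and $I$ be as in Definition 12, and let $X$ and $Y$ be given by Lemma 5. For every edge $ab$ with $a\in A$ and $b\in B$, introduce the new variable
$$Z_{ab}=F_{ab}(X_a,Y_b)\in\{0,1\}.$$
For $a\in A$ and $b\in B$, let
$$T_a=\{b'\in N(a):Z_{ab'}=1\},\qquad T_b=\{a'\in N(b):Z_{a'b}=0\}.$$
For every edge $ab$, exactly one of $b\in T_a$ and $a\in T_b$ holds. By (9), we therefore always have
$$\sum_{a\in A}\mu_a(T_a)+\sum_{b\in B}\mu_b(T_b)=\sum_{a\in A}\sum_{b\in N(a)}\mu_a(b)=\frac{n_r}2. \tag{20}$$

Consider first a vertex $a\in A$. Let $b\in N(a)$, and condition on a value of $R$ for which $b\in I$. If $b\in T_a$, then either $X_b\ne Y_b$ or $F_{ab}(X_a,X_b)=1$. By Lemma 5 and correctness, each of these events has conditional probability at most $\varepsilon$. Lemma 13 then gives
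$$\Pr[b\in T_a\cap I]\le2\varepsilon\rho .$$
Averaging over $b$ according to $\mu_a$, we obtain $\mathbb E\,\mu_a(T_a\cap I)\le2\varepsilon\rho$. The set $T_a$ is determined by $X_a$ and $Y$, and $Y$ is independent of $R$. Theorem 14 with $W=X_a$ now yields
$$\mathbb E\,\mu_a(T_a)\le\frac1{10}+3\varepsilon+\frac3K\,H(X_a). \tag{21}$$

Consider then a vertex $b\in B$. If $a\in T_b\cap I$, then either $X_a\ne Y_a$ or $F_{ab}(Y_a,Y_b)=0$. As above, $\mathbb E\,\mu_b(T_b\cap I)\le2\varepsilon\rho$. The set $T_b$ is determined by $Y_b$ and $X$, and $X$ is independent of $R$. Theorem 14, with $W=Y_b$ and with $X$ in the role of $Y$, yields
$$\mathbb E\,\mu_b(T_b)\le\frac1{10}+3\varepsilon+\frac3K\,H(Y_b). \tag{22}$$

Summing (21) and (22) over all vertices and using (20), we get
$$\frac{n_r}2\le n_r\Big(\frac1{10}+3\varepsilon\Big)+\frac3K\Big(\sum_{a\in A}H(X_a)+\sum_{b\in B}H(Y_b)\Big).$$
Hence the entropies sum to at least $(\frac2{15}-\varepsilon)n_rK$. Since $H(X_a)\le\log|D_a|$ and $H(Y_b)\le\log|D_b|$, the theorem follows. ∎

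By Theorems 11 and 19, for every $\varepsilon\le1/10$ the optimal average share size for $G_r$ lies between $K/30$ and $K$. This gives the bound (2) and answers question (1).

**Corollary 23.** *For every $n$ there is an explicit bipartite graph on $n$ vertices for which every $\frac1{10}$-scheme, and in particular every perfect scheme, has total share size at least*
$$n\cdot\exp\Big(\big(\tfrac1{\sqrt2}-o(1)\big)\sqrt{\ln n\,\ln\ln n}\Big).$$

*Proof.* We may assume that $n$ is large. Let $r$ be the largest integer with $n_r\le n$. Take $\lfloor n/n_r\rfloor$ disjoint copies of $G_r$, and add isolated vertices to reach $n$ vertices. The copies contain at least $n/2$ vertices. A scheme for this graph restricts to a scheme for each copy, so by Theorem 19 its total share size is at least $nK/60$.

Since $n_r\le n<n_{r+1}$, Lemma 10 gives $\ln n=(1+o(1))r^2\ln r$, and hence $\ln\ln n=(2+o(1))\ln r$. Thus
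$$\ln n\,\ln\ln n=(2+o(1))(\ln K)^2,$$
and the claim follows. ∎

The result can also be stated for *conditional disclosure of secrets* [14]. Here two servers hold inputs $a,b\in\{0,1\}^m$, and both know a secret bit and a common random string. Each server sends one message to a referee who knows $a$ and $b$. For a fixed predicate $f$, the referee must recover the secret if $f(a,b)=1$, and must learn nothing about it otherwise.

Such a protocol is *fully robust* [1] if privacy survives reuse of the random string. That is, whenever $f$ vanishes on $A'\times B'$, the joint distribution of the messages for all inputs in $A'$ and $B'$ does not depend on the secret.

**Corollary 24.** *There are explicit predicates on pairs of $m$-bit inputs for which every fully robust protocol has a message of length $2^{\Omega(\sqrt{m\log m})}$.*

*Proof.* Let $r$ be the largest integer with $n_r\le2^{m+1}$. Identify $A$ and $B$ with subsets of $\{0,1\}^m$, and let $f$ be the adjacency predicate of $G_r$, extended by zeros. The messages of a fully robust protocol form a perfect scheme for $G_r$. Now apply Theorem 19 and Lemma 10. ∎

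The following example, which is a standard construction, shows that the same predicates have ordinary protocols with messages of polynomial length. The cost in Corollary 24 is therefore caused by robustness.

**Example 25.** Let $\mathbb F$ be a field with $pq\le|\mathbb F|\le2pq$. Using an injection of $\mathbb F_q\times\mathbb F_p$ into $\mathbb F$, regard each vertex of $G_r$ as a word in $\mathbb F^k$. Let $\sigma_1,\dots,\sigma_k\in\mathbb F$ be Shamir shares of the secret with threshold $r$, and let $\lambda_i,\nu_i\in\mathbb F$ be independent and uniform.

- On input $a\in A$, the first server sends $(\sigma_i+\lambda_ia_i+\nu_i)_{i\in[k]}$.
- On input $b\in B$, the second server sends $(\lambda_ib_i+\nu_i)_{i\in[k]}$.
- On any other input, a server sends a fixed message.

If $a_i=b_i$, the two $i$th entries reveal $\sigma_i$ and nothing else. If $a_i\ne b_i$, they form a uniform pair independent of the Shamir shares. So the referee recovers the secret if $a$ and $b$ agree in at least $r$ positions, and learns nothing otherwise. The messages have length $O(k\log(pq))=O(r^3)=O(m^{3/2})$.

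Our proof bounds a share by the information it carries about the random coalition $I$, so the bound does not grow with the length of the secret. It does not decide whether the ratio of share length to secret length can be superlogarithmic for arbitrarily long secrets. It also leaves open whether some graphs require shares of length $n^{\Omega(1)}$.
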